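\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{Dynamical degrees of pseudo-automorphisms\\ of open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dl}{\Delta}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Gra}{\mathcal{G}}
\newcommand{\Hom}{\mathcal{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{exmp}{Example}

\begin{document}

\maketitle

\begin{abstract}
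We show that, in characteristic zero and in any dimension, the first
dynamical degree of a pseudo-regularizable birational map is an algebraic
integer. This answers a question of Kuznetsova. The same conclusion holds
for every dominant endomorphism of an affine variety.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The first dynamical degree $\la_1(f)$ of a dominant rational self-map is
the exponential growth rate of the degrees of its iterates. When $f$ has an
algebraically stable projective model, $\la_1(f)$ is an eigenvalue of an
integer matrix; birational maps of surfaces always have such
models~\cite{DF}. In general it can be transcendental. This was discovered
by Bell, Diller and Jonsson~\cite{BDJ}, who later found, with Krieger, a
birational example on $\PP^3$~\cite{BDJK}.

A birational self-map of a smooth variety $U$ is a
\textit{pseudo-automorphism} if it restricts to an isomorphism between two
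open sets whose complements have codimension at least two. A birational map
is \textit{pseudo-regularizable} if it is conjugate to a
pseudo-automorphism of some such $U$, which need not be complete. This
class includes all automorphisms of smooth open varieties, and its members
need not have algebraically stable models. Kuznetsova
\cite[Sect.~1]{Kuz} has asked whether a regularizable or
pseudo-regularizable map can have a transcendental first dynamical degree.
We shall see that it cannot: $\la_1(f)$ is always an algebraic integer.
The proof also covers dominant endomorphisms of arbitrary affine
varieties.

The known results in this direction descend from the eigenvaluations of
Favre and Jonsson~\cite{FJ}. They treated polynomial maps of the plane, and
Abboud~\cite{Abb} treated affine surfaces. In arbitrary dimension, Dang and
Favre~\cite{DaF} proved algebraicity for polynomial maps, and Abboud and
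Xie \cite[Thm.~C]{AX} for automorphisms of affine varieties, in both cases
under the hypothesis $\la_1(f)^2 > \la_2(f)$. Without this hypothesis there
may be no valuation which $f$ multiplies by $\la_1(f)$. Even a monomial
automorphism of a $3$-dimensional torus can act on the fastest valuations
as an irrational rotation of a circle.

Our approach is to use the topology of the set of fast valuations. If $f$
acts nilpotently on its reduced homology, the Lefschetz fixed point theorem
supplies an eigenvector. Otherwise we use the main new fact of this paper:
every homology class of that set is detected by a global logarithmic
differential form. A power of $\la_1(f)$ is then an eigenvalue of $f^*$ on
the residues of such forms, up to a root of unity.

In Section~\ref{sec:bundles} we lift a pseudo-automorphism to a torus
bundle which has many regular functions. Section~\ref{sec:val} reviews
valuations and residues. In Section~\ref{sec:forms} we introduce the fast
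valuations and construct the logarithmic forms. Section~\ref{sec:eigen}
works out the two alternatives and states the theorem. The last section
comments on its scope.

\section{Pseudo-automorphisms and torus bundles}
\label{sec:bundles}

Varieties are irreducible and defined over an algebraically closed field of
characteristic zero. Degrees do not change under field extension, so we may
and do work over~$\CC$. The letter $C$ stands for positive constants which
may vary from line to line.

Let $f$ be a dominant rational self-map of a smooth projective variety $X$
of dimension~$d$, with very ample divisor $H$, and put
$\deg f := f^*H \cdot H^{d-1}$. By~\cite{DS}, one has
$\deg f^{m+n} \leq C \deg f^m \deg f^n$, and the limit
$$
\la := \la_1(f) = \lim_{n\to\infty} (\deg f^n)^{1/n}
$$
is a birational invariant. It follows that $\deg f^n \geq \la^n/C$. Write
$\KK$ for the function field and $\sg P := P \circ f$ for $P \in \KK$. Let
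$\deg P$ be the degree of the polar divisor of~$P$. If $x_1,\dots,x_N$
generate $\KK$, then $\max_i \deg(\sg^n x_i)$ and $\deg f^n$ are comparable
up to constant factors. There is nothing to prove if $\la = 1$, so we
assume $\la > 1$ throughout.

Suppose that $f$ is a pseudo-automorphism of a smooth variety~$U$. By
Chow's lemma, we may remove a closed set of codimension at least two and
assume that $U$ is open in a smooth projective~$X$. We now pass to a torus
bundle over $U$, in the manner of the Cox ring construction.

The automorphism $f^*$ of $\Pic(U)$ is compatible with the automorphism of
$\Pic^0(X)$ that $f$ induces through the Albanese variety. The cokernel of
$\Pic^0(X) \to \Pic(U)$ is finitely generated. Let $p_1$ be the
characteristic polynomial of $f^*$ on this cokernel modulo torsion, let
$p_2$ be its characteristic polynomial on $H^1(X,\ZZ)$, and put
$p(T) := (T-1)\,p_1(T)\,p_2(T)$. Then $p$ is monic, $p(0) = \pm 1$, and
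$$
p(f^*)\,H = 0 \quad\text{in } \Pic(U)
$$
once $H$ is replaced by a suitable multiple.

All roots of $p$ have modulus at most~$\la$. For $p_1$, this holds because
$f^n$ pulls a fixed effective divisor back to one of degree at most
$C \deg f^n$. For $p_2$, it follows from the estimate
$$
\int_X i\, f^{n*}\varphi \wedge \overline{f^{n*}\varphi} \wedge H^{d-1}
 \leq C \deg f^n,
$$
valid for each holomorphic $1$-form~$\varphi$.

Let $\Lambda := \ZZ[T]/(p) \oplus \ZZ$, with the automorphism
$M := T \oplus 1$. Define a homomorphism $e \mapsto G_e$ from $\Lambda$ to
the divisors on $U$ by sending $T^i$ to $(f^*)^i H$ for
$0 \leq i < \deg p$, and the last generator to a canonical divisor. Since
$f^*$ fixes the canonical class, there is a homomorphism $e \mapsto g_e$
into $\KK^*$ with $f^*G_e - G_{Me} = \dv g_e$. On the torus bundle
$$
\widehat U := \Spec_U \bigoplus_{e\in\Lambda} \OO_U(G_e)\, y^e
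$$
the formula $\hat\sg(P y^e) := \sg(P)\, g_e\, y^{Me}$ defines a
pseudo-automorphism $\hat f$ covering~$f$. Its iterates satisfy
$$
\hat\sg^n(y^e) = y^{M^n e} \prod_{j=0}^{n-1} \sg^j(g_{M^{n-1-j}e}).
$$
The degree of the right hand side is at most
$C\|M^n\| + C\sum_j \|M^{n-1-j}\| \deg f^j$, and therefore
$\la_1(\hat f) = \la$.

The canonical bundle of $\widehat U$ is the pullback of that of $U$, so it
is trivial by construction. Since $H$ is very ample, and each $G_e + mH$
has sections for large~$m$, the regular functions on $\widehat U$ generate
its function field.

After changing notation, we are left with a smooth quasiprojective variety
$U$ of dimension~$d$ and a map $f$ of one of two types.
\begin{itemize}
\item[(I)] The map $f$ is a pseudo-automorphism of $U$, there is a nowhere
vanishing regular $d$-form $\Omega$ on~$U$, and $\KK$ is generated by
regular functions $x_1,\dots,x_N$ on~$U$.
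\item[(II)] The variety $U$ is a projective resolution of an affine variety
with coordinate ring $\CC[x_1,\dots,x_N]$, and $f$ comes from a dominant
endomorphism of the latter.
\end{itemize}
In both cases $f$ is defined, as a map into $U$, at the generic point of
every prime divisor of~$U$. For type (II) this is the valuative criterion
of properness. In particular, $\sg$ preserves~$\OO(U)$.

\section{Valuations and residues at infinity}
\label{sec:val}

Fix a smooth projective compactification $X_0$ of $U$ whose boundary $D_0$
is a simple normal crossing divisor. For type (II), we require $X_0$ to map
to the projective closure of the affine variety. By a \textit{model} we
mean a smooth projective variety $Y$ with a birational morphism to $X_0$,
such that the reduced preimage $D_Y = \sum_i E_i$ of $D_0$ has simple
normal crossings and all nonempty intersections
$E_J := \bigcap_{j\in J} E_j$ are irreducible. We put $E_\emptyset := Y$,
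and we may suppose that $X_0$ is a model. Models form a directed set, where
$Y \geq X$ means that the birational map $\pi\colon Y \to X$ is a morphism.

Valuations on $\KK$ are real and trivial on~$\CC$; for the facts recalled
here, see~\cite{JM}. We write $f_*v := v \circ \sg$ and $L(v) := v(D_0)$.
If $E_J \neq \emptyset$, each weight $w \in \RR_+^J$ defines a monomial
valuation $v_w$ at the generic point of~$E_J$. These cones, which we simply
call $J$, form a cone complex $\Dl_Y$. Its rays form a simplicial complex
$\PP\Dl_Y$, whose simplices we denote by the same letters. The retraction
$r_Y$ sends a valuation $v$ to the point of $\Dl_Y$ with
weights~$v(E_i)$. For an effective divisor $G$ on~$Y$,
\begin{equation}
(r_Y v)(G) \leq v(G),
\quad\text{with equality if $G$ is supported on $D_Y$}.
\label{eq:retract}
\end{equation}

Every rational subdivision of $\Dl_Y$ is refined by the complex of a model
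obtained by toroidal blowups. Every Abhyankar valuation is quasimonomial,
so it lies in some $\Dl_Y$ provided $L(v) > 0$. The map $f_*$ preserves
Abhyankar valuations, because $\KK$ is finite over $\sg\KK$. For any two
models $Y$ and $Y'$, the map $r_{Y'} f_* \colon \Dl_Y \to \Dl_{Y'}$ is
continuous and piecewise linear with integer coefficients, since each of
its coordinates is a difference of the values of $v_w$ on two ideals.

Let $Y \geq X$. Then $r_X r_Y = r_X$, and $r_X$ is linear on each cone
of~$\Dl_Y$. We have $K_Y + D_Y = \pi^*(K_X + D_X) + G$ with $G$ effective.
The complex $\Dl_X$ is the zero locus of the log discrepancy of $(X,D_X)$,
so it consists of those cones of $\Dl_Y$ whose strata are not contained
in~$G$. Each cone $J$ of $\Dl_X$ is thus subdivided by cones of $\Dl_Y$,
and we call those of full dimension the \textit{pieces} of~$J$.

A monomial valuation with $\QQ$-independent weights has these weights as a
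basis of its value group, and its residue field is the function field of
its stratum. Hence a piece $J'$ of $J$ is spanned by a basis of $\ZZ^J$,
and $E_{J'} \to E_J$ is birational. Conversely,
\begin{equation}
\text{if $\dim \pi(E_{J'}) = \dim E_{J'}$ and $r_X$ is injective on $J'$,
then $J'$ is a piece.}
\label{eq:piece}
\end{equation}
Indeed, $\pi(E_{J'})$ is then a stratum $E_J$ with $|J| = |J'|$. A very
general valuation in $J'$ takes $\QQ$-independent values on the regular
parameters at the generic point of $E_J$, and so it is monomial there.

We need a uniform Lipschitz estimate, of the kind proved in~\cite{BFJIz}:
on a fixed model,
\begin{equation}
|v_w(P) - v_{w'}(P)| \leq C \deg(P)\, |w - w'|
\quad\text{for } P \in \KK^*,\ w,w' \in \RR_+^J.
\label{eq:Lip}
\end{equation}
To see it, fix a point of $E_J$ and local coordinates $z_1,\dots,z_d$ there
which are ratios of sections of a very ample divisor $H$, with
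$E_j = \{z_j = 0\}$ for $j \in J$. Let $g$ be a local equation of an
effective divisor~$G$. The components of $G$ through the point are mapped
by $z$ to hypersurfaces of no greater degree. So $g$ divides a nonzero
polynomial $Q(z)$ of degree at most $G \cdot H^{d-1}$. The functions
$v_w(g)$ and $v_w(Q/g)$ are nondecreasing in each $w_j$, and their sum has
slopes at most $\deg Q$. Hence $v_w(g)$ has slopes at most $\deg Q$, too.
Applying this to the zeros and poles of $P$ gives~\eqref{eq:Lip}.

\vspace{6pt}

We turn to residues. For $1 \leq q \leq d$, the space
$H^0(Y, \Omega^q_Y(\log D_Y))$ of logarithmic $q$-forms does not depend on
the model. It is preserved by $f^*$: the pullback of such a form is regular
at the generic point of each prime divisor of $U$, and has at most a
logarithmic pole along each component of~$D_0$.

For an oriented cone $J$ with $|J| = q$, the iterated residue
$\Res_J\eta$ is a regular function on $E_J$, hence a constant. We use the
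following consequence of Deligne's theory \cite[Sect.~3.2]{Del}.
\textit{An alternating family of numbers $(\rho_J)$ is the family of
residues of a logarithmic $q$-form if and only if}
\begin{equation}
\sum_{i \notin I} \rho_{iI}\, [E_{iI}] = 0 \quad\text{in } H^2(E_I,\CC),
\quad\text{whenever } |I| = q-1.
\label{eq:Deligne}
\end{equation}
This is because the weight spectral sequence degenerates at the second
page, so that the solutions of \eqref{eq:Deligne} form the space
$\mathrm{Gr}^W_{2q} H^q(U)$. This space has type $(q,q)$, and the
logarithmic $q$-forms map onto it. The criterion holds for any simple
normal crossing pair, if disconnected strata are treated component by
component.

Let $g$ be an iterate of $f$, or the identity, and let $J$ be a cone of
$\Dl_Y$ with $|J| = q$. On an open part of $J$ where $r_{Y'} g_*$ is linear
with integer matrix $(m_{ij})$, we have
\begin{equation}
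\Res_J(g^*\eta)
 = \sum_{|J'| = q} \det(m_{ij})_{i\in J',\, j\in J}\; \Res_{J'}\eta,
\label{eq:res}
\end{equation}
summed over the cones $J'$ of~$\Dl_{Y'}$. For the proof, take
$\QQ$-independent weights $w$ in that part. After toroidal blowups, $g$ is
a morphism at the centre of $v_w$, and it pulls back the local equations
$z_i$ of the boundary to monomials times units. These blowups are
unimodular changes of coordinates, so they do not change the residue. In
the local expression of $\eta$, only the terms
$h_{J'}\, d\log z_{J'}$ contribute, and $h_{J'}$ equals $\Res_{J'}\eta$
along~$E_{J'}$. This gives \eqref{eq:res}. It says that the constant forms
$\sum_J \Res_J\eta \; dw_J$ on the cone complexes are compatible with
pullback.

Let $V^q$ be the space of logarithmic $q$-forms with real residues, modulo
those with zero residues. By \eqref{eq:res}, it does not depend on the
model. By \eqref{eq:Deligne}, the forms with integer residues make up a
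lattice in $V^q$, and $f^*$ preserves this lattice. When $g = f^n$, the
$m_{ij}$ are slopes of functions $w \mapsto v_w(\sg^n z)$, with $z$ in a
fixed finite set of local equations. So \eqref{eq:Lip} and \eqref{eq:res}
give $\|f^{n*}\| \leq C (\deg f^n)^q$ on~$V^q$. Consequently,
\begin{equation}
\text{the eigenvalues of $f^*$ on $V^q$ are algebraic integers of modulus
at most $\la^q$.}
\label{eq:spec}
\end{equation}

\section{Logarithmic forms from cycles of valuations}
\label{sec:forms}

We first construct an eigenfunction of $f_*$, by the averaging procedure
used for nef eigenclasses in~\cite{BFJ}. Put
$$
u_n(v) := \max\{0, -v(\sg^n x_1), \dots, -v(\sg^n x_N)\},
$$
and let $d_n$ be the largest order of a pole of the $\sg^n x_i$ along a
component of~$D_0$. Then $0 \leq u_n \leq d_n L$, and $d_n$ is comparable
to $\deg f^n$. On a sufficiently high model $Y$, the divisor
$\sum_i u_n(E_i) E_i$ has no base points, and $u_n(v)$ is the value of $v$
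on this divisor.

Let $\Cone$ be the set of finite sums $\sum_n c_n u_n$ with $c_n \geq 0$
and $\sum_n c_n d_n \leq 1$. Each $u \in \Cone$ is given by a nef effective
real divisor supported on the boundary of some model. On the cones of any
fixed model, the elements of $\Cone$ are convex, and by \eqref{eq:Lip} they
are uniformly Lipschitz.

For $t > \la$, the function
$$
\theta_t := \frac{\sum_n t^{-n} u_n}{\sum_n t^{-n} d_n}
$$
lies between $0$ and $L$, and its values on the components of $D_0$ add up
to at least~$1$. The denominator tends to infinity as $t \downarrow \la$,
because $d_n \geq \la^n/C$. Let $\theta$ be a cluster point of the
$\theta_t$ as $t \downarrow \la$, for the topology of pointwise
convergence. From $u_n \circ f_* = u_{n+1}$ and \eqref{eq:retract}, we get
\begin{equation}
\theta(f_* v) = \la\, \theta(v), \qquad \theta(r_Y v) \geq \theta(v),
\qquad 0 \leq \theta \leq L.
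\label{eq:theta}
\end{equation}
On each $\Dl_Y$, the function $\theta$ is nonzero, homogeneous, Lipschitz
and convex on cones. It is a locally uniform limit there of elements
of~$\Cone$. The fast valuations of the Introduction form the nonempty open
sets
$$
B_Y := \{\theta > 0\} \subseteq \PP\Dl_Y.
$$

For a cone $J$ with $|J| = k \geq 1$, let $dx$ be Lebesgue measure on the
simplex $\sum_j w_j = 1$, normalized to have mass one. For a positive
homogeneous function $h$ on $J$, put
$$
\vol_J(h) := \int_J h^{-k}\, dx,
$$
which is $k!$ times the volume of $\{h \leq 1\}$. Put also
$\vol_\emptyset := 1$. Suppose $h \geq 0$ is linear on a piece $J'$ of $J$,
with values $a_i$ on its generators, and write
$a_{J'} := \prod_{i\in J'} a_i$. Since $J'$ is unimodular,
\begin{equation}
\int_{J'} h^{-k}\, dx = \frac{1}{a_{J'}}, \qquad
a_{J'} \biggl( \int_{J'} \varphi\, dx \biggr)^2
 \leq \int_{J'} \varphi^2 h^k\, dx
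\label{eq:CS}
\end{equation}
for any bounded function $\varphi$. The inequality is that of
Cauchy--Schwarz, and it is trivial when $a_{J'} = 0$.

Now let $X$ be any model. Let $z = \sum_J z_J J$ be a real simplicial
$(q-1)$-cycle whose closed simplices lie in~$B_X$. We use reduced homology,
so $\sum_J z_J = 0$ when $q = 1$. Define a linear form on $V^q$ by
\begin{equation}
\Pi_z(\eta) := \sum_J z_J \Res_J\eta \; \vol_J(\theta).
\label{eq:period}
\end{equation}
It does not change when $z$ is subdivided by passing to a higher model. The
aim of this section is to prove that
\begin{equation}
\Pi_z = 0 \quad\Longrightarrow\quad
[z] = 0 \ \text{ in } \widetilde H_{q-1}(B_X,\RR).
\label{eq:key}
\end{equation}
The argument combines the Hodge index theorem on the strata with a
combinatorial Bochner identity, in the spirit of Garland's
method~\cite{Gar}.

Take any class in $\widetilde H^{q-1}(B_X,\RR)$. Represent its restriction
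to the subcomplex of simplices contained in $B_X$ by a simplicial cocycle
$c$, and extend $c$ by zero to a cochain on~$\PP\Dl_X$. It is enough to
find $\eta \in V^q$ with $\Pi_z(\eta) = \langle c,z\rangle$.

In what follows, $I$, $J$, $S$ denote cones of $\Dl_X$ with $q-1$, $q$,
$q+1$ generators respectively. The letters $I'$, $J'$, $S'$ denote cones of
the same dimensions on a higher model. We fix a very ample divisor $H$ on
$X$, and use the same letter for its pullbacks. When $q < d$, we put
$A := H^{d-q-1}$. Let $\eps > 0$ be small; constants will not depend
on~$\eps$.

\vspace{6pt}

\textit{A cochain with small coboundary.}
If $(\delta c)_S \neq 0$, then $\theta$ vanishes at some point of the
$q$-simplex~$S$. Choose a smooth probability density
$\varphi_S \leq C\eps^{-q}$, compactly supported in the interior of $S$ and
within distance $\eps$ of that point.

There is a smooth $(q-1)$-form $\omega$ on the $q$-skeleton of $\PP\Dl_X$
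such that
$$
\int_J \omega = c_J, \qquad d\omega = (\delta c)_S\, \varphi_S\, dx
\quad\text{on each } S,
$$
and whose restriction to the $(q-1)$-skeleton is independent of~$\eps$. To
construct it, take a bump form of integral $c_J$ in the interior of
each~$J$. Extend these to each $S$ so as to be closed near $\partial S$.
Then add a form compactly supported in the interior of $S$ to obtain the
prescribed derivative; this is possible because the total integrals agree.

Choose $u \in \Cone$ with $|u - \theta| \leq \eps$ on the simplices
of~$\PP\Dl_X$. Then $u \leq C$ on all of them, $u > 0$ on the support of
$z$, and $u \leq C\eps$ on the support of each~$\varphi_S$. Let $Y \geq X$
be a model on which $u$ is a nef divisor $\sum_i a_i E_i$, with
$a_i \geq 0$. Define a cochain on $\PP\Dl_Y$ by
$b_{J'} := \int_{J'} r_X^*\omega$ if $r_X$ maps $J'$ into the $q$-skeleton,
and by $b_{J'} := 0$ otherwise. We claim that
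\begin{align}
\sum_{J'} a_{J'}\, b_{J'}^2\; (E_{J'} \cdot H^{d-q}) &\leq C,
\label{eq:energy}
\\
\sum_{S'} a_{S'}\, (\delta b)_{S'}^2\; (E_{S'} \cdot A) &\leq C\eps
\qquad\text{if } q < d.
\label{eq:error}
\end{align}

If $E_{S'} \cdot A \neq 0$, then $\pi(E_{S'})$ has codimension $q+1$. So
$r_X$ maps $S'$ into the $q$-skeleton, and
$(\delta b)_{S'} = \int_{S'} r_X^* d\omega$. By \eqref{eq:piece}, this
vanishes unless $S'$ is a piece of some $S$, in which case
$E_{S'} \cdot A = E_S \cdot A$. By \eqref{eq:CS}, the pieces of $S$
contribute at most $C \int_S \varphi_S^2 u^{q+1}\, dx \leq C\eps$. This
proves \eqref{eq:error}. The same reasoning on the $(q-1)$-skeleton, where
$\omega$ is fixed, proves~\eqref{eq:energy}.

\vspace{6pt}

\textit{A harmonic representative.}
Among the cochains which differ from $b$ by a coboundary, those minimizing
the left side of \eqref{eq:energy} form a nonempty affine space. We replace
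$b$ by one of them. If $q < d$, we also fix an ample divisor $H'$ on $Y$,
and choose $b$ in that affine space so as to minimize
$\sum_{J'} a_{J'} b_{J'}^2\, (E_{J'} \cdot H' \cdot A)$. The estimates
\eqref{eq:energy} and \eqref{eq:error} still hold, and so does the equality
$\langle b,z\rangle = \langle c,z\rangle$. Put
$$
\rho_{J'} := a_{J'} b_{J'}, \qquad
m_{I'} := \sum_{i \notin I'} \rho_{iI'}\, E_{iI'},
$$
so that $m_{I'}$ is a real divisor on~$E_{I'}$. Varying $b$ by the
coboundary of the indicator of $I'$, we find
\begin{equation}
m_{I'} \cdot H^{d-q} = 0 \quad\text{for every } I'.
\label{eq:harm}
\end{equation}

We next check that $\rho$ descends to~$X$. Let $Z \subseteq X$ be the
intersection of $d-q$ general members of $|H|$, and let $Z'$ be its
preimage in~$Y$. Both are smooth of dimension $q$ and transverse to the
boundary. The components of a nonempty curve $Z' \cap E_{I'}$ are
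algebraically equivalent in $E_{I'}$: either there is only one, or they are
general fibres of the Stein factorization of $\pi|_{E_{I'}}$. By
\eqref{eq:harm}, $m_{I'}$ has degree zero on each of them. The criterion
\eqref{eq:Deligne}, applied to $Z'$, now gives a logarithmic $q$-form $\xi$
with residue $\rho_{J'}$ at every point of $Z' \cap E_{J'}$.

We may regard $\xi$ as a logarithmic form on~$Z$. Its iterated residue
along the stratum of a cone agrees with that along the stratum of any
piece, since the pieces are unimodular. In particular, $\rho_{J'}$ has the
same value $\rho_J$ on all pieces of $J$, when these are oriented like~$J$.
Likewise, if $I'$ is a piece of $I$, then
\begin{equation}
\pi_* m_{I'} = m_I := \sum_{i \notin I} \rho_{iI}\, E_{iI}.
\label{eq:push}
\end{equation}
Indeed, both sides cut out the same divisor on the general curve
$Z \cap E_I$, namely the divisor of residues of the $1$-form $\Res_I\xi$.

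By \eqref{eq:CS}, we now have
\begin{equation}
\sum_J z_J\, \rho_J \vol_J(u) = \langle b,z\rangle = \langle c,z\rangle.
\label{eq:pairing}
\end{equation}
Moreover, the $\rho_J$ are bounded independently of~$\eps$. For if
$\rho_J \neq 0$, then $a_{J'} > 0$ on every piece of $J$, and
\eqref{eq:energy} gives $\rho_J^2 \vol_J(u) \leq C$, whereas
$\vol_J(u) \geq 1/C$.

\vspace{6pt}

\textit{The Bochner identity.}
It remains to show that the class of $m_I$ in $H^2(E_I,\RR)$ tends to zero
with~$\eps$. By \eqref{eq:harm} and \eqref{eq:push}, we have
$m_I \cdot H^{d-q} = 0$. This settles the case $q = d$, where $E_I$ is a
curve, so let $q < d$.

We first observe that
\begin{equation}
m_{I'}^2 \cdot A \leq 0 \quad\text{for every } I'.
\label{eq:neg}
\end{equation}
By the Hodge index theorem, the form
$(\alpha,\beta) \mapsto \alpha \cdot \beta \cdot E_{I'} \cdot A$ on the
divisor classes of $Y$ has at most one positive eigenvalue. It is therefore
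nonpositive on the orthogonal complement of any nef class outside its
kernel. If $H$ is outside the kernel, \eqref{eq:neg} follows from
\eqref{eq:harm}. If $H$ is in the kernel, varying $b$ at $I'$ does not
affect the first minimization, and the second one gives
$m_{I'} \cdot H' \cdot A = 0$. Then \eqref{eq:neg} follows unless $H'$ is
in the kernel as well. In that case the form is zero, since $H'$ is ample.

For commuting variables $e_i$, with $e_{J'} := \prod_{i\in J'} e_i$, and
for any alternating family $b$, there is a polynomial identity
$$
\sum_{I'} e_{I'} \Bigl( \sum_i b_{iI'}\, e_i \Bigr)^2
 + \sum_{S'} e_{S'}\, (\delta b)_{S'}^2
 = \Bigl( \sum_i e_i \Bigr) \sum_{J'} e_{J'}\, b_{J'}^2,
$$
where the sums run over all subsets of the appropriate sizes. For positive
$e_i$, this is the relation
$|\iota_\zeta b|^2 + |\zeta \wedge b|^2 = |\zeta|^2 |b|^2$ in the exterior
algebra on orthogonal vectors of squared lengths $e_i$, whose sum
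is~$\zeta$.

Substitute $e_i := a_i [E_i]$ in the cohomology ring of $Y$. Subsets which
are not cones drop out, and $\sum_i e_i$ becomes the nef class~$u$. After
multiplying by $A$, we obtain
$$
\sum_{a_{I'} > 0} \frac{m_{I'}^2 \cdot A}{a_{I'}}
 + \sum_{S'} a_{S'} (\delta b)_{S'}^2\, (E_{S'} \cdot A)
 = \sum_{J'} a_{J'} b_{J'}^2\, (u \cdot E_{J'} \cdot A) \geq 0.
$$
In view of \eqref{eq:error}, this yields
\begin{equation}
\sum_{a_{I'} > 0} \frac{-\,m_{I'}^2 \cdot A}{a_{I'}} \leq C\eps,
\label{eq:Bochner}
\end{equation}
where every term on the left is nonnegative, by~\eqref{eq:neg}.

Fix a cone~$I$. If $a_{I'} = 0$ for some piece $I'$ of $I$, then
$m_I = \pi_* m_{I'} = 0$. Otherwise, write $m_{I'} = \pi^* m_I + G'$ for
each piece, where $G'$ is exceptional for $E_{I'} \to E_I$. The divisor
$G'$ is orthogonal to all pullbacks, so $G'^2 \cdot A \leq 0$ by the Hodge
index theorem. Hence $m_{I'}^2 \cdot A \leq m_I^2 \cdot A$. Keeping only
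the pieces of $I$ in \eqref{eq:Bochner}, we get
$$
\vol_I(u)\, (-m_I^2 \cdot A) \leq C\eps.
$$
Now $\vol_I(u) \geq 1/C$, and $-m^2 \cdot A$ is positive definite on the
primitive real $(1,1)$-classes of the fixed variety~$E_I$. So
$[m_I] \to 0$ as $\eps \to 0$.

Along some sequence $\eps \to 0$, the bounded families $(\rho_J)$ converge.
The limit satisfies \eqref{eq:Deligne}, so it is the family of residues of
some $\eta \in V^q$. Since $\vol_J(u) \to \vol_J(\theta)$ for the simplices
of $z$, equation \eqref{eq:pairing} becomes
$\Pi_z(\eta) = \langle c,z\rangle$. This establishes~\eqref{eq:key}.

\section{Dynamical degrees as eigenvalues}
\label{sec:eigen}

The sets $B_Y$ are usually not compact, but convexity lets us retract them
onto finite complexes. Identify $\PP\Dl_Y$ with
$\{L = 1\} \subset \Dl_Y$, and take a linear subdivision of mesh at
most~$\eps$. Form a derived subdivision by choosing one point in the
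relative interior of each simplex, taking a zero of $\theta$ whenever
possible. Let $N_0$ be the full subcomplex on the chosen zeros, and $N_1$
the full subcomplex on the other vertices.

By convexity, $\theta = 0$ on~$N_0$. Each point of $N_1$ lies in an open
simplex of the first subdivision on which $\theta$ has no zero, so
$N_1 \subseteq B_Y$. Any $x \in B_Y \setminus N_1$ lies on a unique join
segment from $N_0$ to $N_1$. Along this segment $\theta$ is convex,
nonnegative and initially zero, hence nondecreasing. Sliding along the
segments gives a deformation retraction
\begin{equation}
h\colon B_Y \to N_1 \quad\text{with}\quad
|h(x) - x| \leq \eps, \quad \theta(h(x)) \geq \theta(x).
\label{eq:slide}
\end{equation}
In particular, $B_Y$ has finitely generated homology.

A basis of $\widetilde H_{q-1}(B_Y,\RR)$ can be represented by simplicial
cycles on a toroidal blowup of~$Y$. By \eqref{eq:key}, the corresponding
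forms $\Pi_z$ are linearly independent. Thus
$$
\dim \widetilde H_{q-1}(B_Y,\RR) \leq \dim V^q
$$
for every model. We now fix a model $X$ for which the sum of these Betti
numbers is maximal. For $Y \geq X$, the map $r_X$ retracts $B_Y$ onto
$B_X$, by \eqref{eq:theta}. By maximality it induces isomorphisms in real
homology, and we write $\Hom_q$ for the common value of
$\widetilde H_{q-1}(B_Y,\RR)$.

The map $F_Y := r_Y f_* \colon \Dl_Y \to \Dl_Y$ satisfies
\begin{equation}
\theta(F_Y x) \geq \la\, \theta(x),
\label{eq:expand}
\end{equation}
so it induces a continuous self-map $\bar F_Y$ of~$B_Y$. Since
$r_X F_Y = F_X$ on $\Dl_X$, all these maps induce the same operator $F_*$
on~$\Hom_q$. It preserves the lattice of integral classes of~$B_X$. There
are two cases.

\vspace{6pt}

\textit{Suppose first that $F_*$ is not nilpotent on some $\Hom_q$.}
Let $\Gra \subseteq (V^q)^* \oplus \Hom_q$ be the set of pairs
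$(\Pi_z,[z])$, where $z$ runs over the simplicial $(q-1)$-cycles in $B_Y$
for all $Y \geq X$. Any two such cycles live on a common model, so $\Gra$
is a linear subspace. It projects onto $\Hom_q$, and by \eqref{eq:key} it
projects injectively into~$(V^q)^*$. We claim that
\begin{equation}
(\Pi_z, [z]) \in \Gra \quad\Longrightarrow\quad
(\la^{-q}\, \Pi_z \circ f^*,\; F_*[z]) \in \Gra.
\label{eq:stable}
\end{equation}

For any $Y' \geq X$, the image $z'$ of $z$ under $r_{Y'} f_*$ is a rational
polyhedral cycle in~$B_{Y'}$. It is simplicial on a toroidal blowup of
$Y'$, and its class is $F_*[z]$. By \eqref{eq:res} and a change of
variables,
$$
\Pi_{z'}(\eta)
 = \sum_J z_J \Res_J(f^*\eta)\; \vol_J(\theta \circ r_{Y'} f_*).
$$
As $Y'$ increases, the continuous functions $\theta \circ r_{Y'} f_*$
decrease. If $x$ is in the support of $z$, then $f_*x$ is an Abhyankar
valuation with $L(f_*x) > 0$. It therefore lies in $\Dl_{Y'}$ for large
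$Y'$, and then $\theta(r_{Y'} f_* x) = \la\theta(x)$. By Dini's theorem for
nets, these functions converge uniformly to $\la\theta$ on the support
of~$z$. Hence $\Pi_{z'} \to \la^{-q}\, \Pi_z \circ f^*$. As $\Gra$ is
closed, \eqref{eq:stable} follows.

Thus $F_*$ on $\Hom_q$ is a subquotient of the transpose of $\la^{-q} f^*$
on~$V^q$. For each eigenvalue $\kappa$ of $F_*$, the number $\la^q\kappa$
is an eigenvalue of~$f^*$. By \eqref{eq:spec}, all these $\kappa$ lie in
the closed unit disc. They are the eigenvalues of an integer matrix, so by
Kronecker's theorem the nonzero ones are roots of unity. At least one is
nonzero. We conclude that $\la^q$ is an algebraic integer, and that it is
the spectral radius of $f^*$ on~$V^q$.

\vspace{6pt}

\textit{Suppose now that $F_*$ is nilpotent on every $\Hom_q$.}
Let $Y \geq X$, and take $h$ as in \eqref{eq:slide}. The self-map
$h \circ \bar F_Y$ of the finite complex $N_1$ has Lefschetz number~$1$, so
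it has a fixed point~$x$. Then $|x - \bar F_Y x| \leq \eps$, and
\eqref{eq:expand} gives
$$
\theta(x) \geq \theta(\bar F_Y x) \geq \frac{\la\,\theta(x)}{L(F_Y x)}.
$$
Since $\theta(x) > 0$, this means that $L(F_Y x) \geq \la$. Letting
$\eps \to 0$ in the compact set $\{L = 1\}$, we obtain $v_Y \in \Dl_Y$ with
\begin{equation}
r_Y f_* v_Y = t_Y\, v_Y, \qquad L(v_Y) = 1, \qquad t_Y \geq \la.
\label{eq:fixed}
\end{equation}
The number $t_Y$ is an eigenvalue of one of the integer matrices which
define $F_Y$, so it is an algebraic integer.

We shall show that $t_Y = \la$ for large~$Y$. For this we need a finite set
$\Phi \subset \KK^*$ with the following property. For each $n$ and all
sufficiently large $Y$, some $P \in \Phi$ satisfies
\begin{equation}
|v_Y(P)| \geq 1, \qquad
v_Y(\sg^k P) = t_Y^k\, v_Y(P) \ \ (k \leq n), \qquad
|v_Y(\sg^n P)| \leq C \deg f^n,
\label{eq:powers}
\end{equation}
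with $C$ independent of $n$ and~$Y$.

For type (II), take $\Phi := \{x_1,\dots,x_N\}$. Here $u_0 \geq L$, so
$v_Y(P) \leq -1$ for some $P \in \Phi$. When $Y$ is large, the functions
$v \mapsto \max\{0, -v(\sg^k P)\}$ with $k \leq n$ are given by boundary
divisors on $Y$, and are therefore unchanged by~$r_Y$. Then
\eqref{eq:powers} follows from \eqref{eq:fixed} by induction on $k$,
together with $u_n \leq d_n L$.

For type (I), we first bound the log discrepancy $\mathsf{a}(v_Y)$ relative
to $X_0$, by a Jacobian argument like the one for thinness in~\cite{FJ}. We
use two facts from \cite[Sect.~5]{JM}: one has
$\mathsf{a}(r_Y v) \leq \mathsf{a}(v)$; and for an effective divisor $G$ on
$X_0$, the value $v(G)$ is at most $\mathsf{a}(v)$ times the multiplicity
of $G$ at the centre of~$v$. The latter gives
\begin{equation}
v(G) \leq C\, \mathsf{a}(v) \deg G.
\label{eq:Izumi}
\end{equation}

Put $\mathsf{a}_\Omega(v) := \mathsf{a}(v) + v(\dv\Omega)$. Since
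$\dv\Omega$ is supported on $D_0$, we have
$|\mathsf{a}_\Omega - \mathsf{a}| \leq CL$ and
$\mathsf{a}_\Omega(r_Y v) \leq \mathsf{a}_\Omega(v)$. The Jacobian
$\chi := f^*\Omega/\Omega$ is a unit on $U$, so $|v(\chi)| \leq CL(v)$. The
change of variables formula and \eqref{eq:fixed} give
$$
t_Y\, \mathsf{a}_\Omega(v_Y) \leq \mathsf{a}_\Omega(f_* v_Y)
 = \mathsf{a}_\Omega(v_Y) + v_Y(\chi) \leq \mathsf{a}_\Omega(v_Y) + C.
$$
As $t_Y \geq \la > 1$, both $\mathsf{a}_\Omega(v_Y)$ and
$\mathsf{a}_\Omega(f_* v_Y)$ are bounded above. Since
$L(f_* v_Y) = t_Y \geq 1$, it follows that $\mathsf{a} \leq CL$ at both
$v_Y$ and $f_* v_Y$, with $C$ independent of~$Y$.

Fix an effective divisor $G$ on $X_0$. By \eqref{eq:Izumi}, there is an
integer $m$, independent of $Y$, such that $v(G) \leq mL(v)$ for
$v = f_* v_Y$ and for $v = r_Y f_* v_Y$. For these two valuations, $v(G)$
is the value of $v$ on the ideal $\OO(-G) + \OO(-mD_0)$. On a large model
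this ideal defines a boundary divisor, so the two values agree. Applying
this to zeros and poles, we see that any given $P \in \KK^*$ satisfies
$v_Y(\sg P) = t_Y\, v_Y(P)$ for large~$Y$.

Now let $\Phi$ consist of local equations of $D_0$ on a finite open cover
of~$X_0$. One of them has $v_Y(P) = L(v_Y) = 1$. The last inequality in
\eqref{eq:powers} comes from \eqref{eq:Izumi}. So \eqref{eq:powers} holds
for type (I) as well.

For each $P \in \Phi$, fix a nontrivial polynomial relation among the $d+1$
functions $P, \sg P, \dots, \sg^d P$. Any valuation takes equal values on
two distinct monomials of this relation. By \eqref{eq:powers}, for large
$Y$ the number $t_Y$ is therefore a root of one of finitely many nonzero
integer polynomials of degree at most~$d$. On the other hand, for each $n$
and all large $Y$,
$$
\la \leq t_Y \leq (C \deg f^n)^{1/n}.
$$
So $t_Y$ tends to $\la$ while staying in a finite set, and eventually
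$t_Y = \la$. In this second case, $\la$ is an algebraic integer of degree
at most~$d$.

\vspace{6pt}

Together with the reduction made in Section~\ref{sec:bundles}, the two
cases give our main result.

\begin{thm}
Over an algebraically closed field of characteristic zero, let $f$ be a
pseudo-regularizable birational map, or a dominant endomorphism of an
affine variety. Then $\la_1(f)$ is an algebraic integer.

If $f$ is an endomorphism of a complex affine variety of dimension $d$,
with resolution $U$, then either $\la_1(f)$ has degree at most $d$
over~$\QQ$, or $\la_1(f)^q$ is the spectral radius of $f^*$ on
$\mathrm{Gr}^W_{2q} H^q(U)$ for some $q \in \{1,\dots,d\}$.
\qed
\end{thm}

\begin{exmp}
The second alternative is needed. Consider the monomial automorphism of
$(\CC^*)^3$ given by the companion matrix of $T^3 + T - 1$. This matrix
appears in \cite{BDJK}, and the map has no algebraically stable
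model~\cite{Kuz}. Its two largest eigenvalues are complex conjugates, and
their modulus $\la$ has minimal polynomial $T^6 - T^4 - 1$.

For a toric model, $\Dl_X = \RR^3$, and $\theta$ is a Euclidean norm of the
projection onto the expanding plane. So $B_X$ is a $2$-sphere with two
points removed. Its first homology is detected by a logarithmic $2$-form,
and $\la^2$ is the spectral radius of $f^*$ on $V^2 = \Lambda^2\RR^3$.
\end{exmp}

\begin{exmp}
Consider a cluster algebra whose exchange matrix has full rank. The union
of a seed torus and its neighbours is a smooth variety, which mutation
changes only in codimension at least two \cite[Sect.~3]{GHK}. A sequence of
mutations and permutations which restores the exchange matrix therefore
defines a pseudo-automorphism of this variety. Hence the algebraic entropy
$\log\la_1$ of every such cluster transformation is the logarithm of an
algebraic integer.
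\end{exmp}

\section{Transcendence and contracted hypersurfaces}
\label{sec:scope}

Lonjou and Urech \cite{LU} showed that a birational map is
pseudo-regularizable exactly when the number of irreducible hypersurfaces
contracted by its iterates is bounded. The theorem can thus be read as a
necessary condition for transcendence. If the first dynamical degree of a
birational map is not an algebraic integer, then its iterates contract an
unbounded number of hypersurfaces. Kuznetsova \cite{Kuz} verified this for
the example of~\cite{BDJK}; we now see that every example in characteristic
zero must share this feature.

The restriction to the first dynamical degree is essential, at least for
endomorphisms, since there is a polynomial map of affine $3$-space whose
second dynamical degree is transcendental~\cite{Second}. Our argument uses
resolution of singularities and mixed Hodge theory, and leaves positive
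characteristic open. It also leaves open the case of noninvertible
endomorphisms of varieties which are neither affine nor complete, for which
we have no substitute for the last inequality in~\eqref{eq:powers}.

\end{document}
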